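\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\mathrm{vol}}
\begin{document}

\title{\textbf{One-dimensional Riemannian foliations\\ of compact Einstein manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The one-dimensional Riemannian foliations of closed Einstein manifolds are
classified in every dimension, with singular leaves allowed. Up to a double
covering, the leaves are always the orbits of a Killing vector field. No
assumption is made on the mean curvature or on the closures of the leaves.
As an application, every regular one-dimensional Riemannian foliation of a
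simply connected symmetric space of non-negative curvature is homogeneous.
\end{abstract}

\section{Introduction}

The orbits of a Killing vector field are locally equidistant. The converse
question is much older than the theory of Riemannian foliations: in
Relativity an equidistant family of world lines is a rigid motion in the
sense of Born, and Herglotz \cite{H} and Noether \cite{N} proved in 1910 that
a rotating rigid motion of Minkowski space comes from a Killing field. The
Riemannian counterpart is due to Gromoll and Grove \cite{GG}. It implies that
the one-dimensional Riemannian foliations of spheres and Euclidean spaces are
homogeneous. The same conclusion was later obtained for $S^2\times\mathbb{R}$
in \cite{GT} and for compact Lie groups with bi-invariant metrics in
\cite{Mu}; see \cite{GW} for a general account. On the other hand, it fails
for generic left invariant metrics on $S^3$ (see \cite{MS}). A recent result
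in the same direction is that of \cite{LMR}: on a compact normal homogeneous
space, Riemannian foliations with closed leaves have basic mean curvature.

It is natural to ask whether constant curvature can be replaced by the
Einstein condition. This problem was studied for space-times in \cite{WE} and
for Riemannian manifolds in \cite{Pak}. For regular foliations of closed
manifolds, the case of a non-positive Einstein constant is governed by the
integral formula of \cite{Ra}. For a positive constant, to the best of our
knowledge, the existing results need either a special ambient space or an
extra hypothesis on the foliation, such as basic mean curvature. The goal of
this article is to solve the problem for all closed Einstein Riemannian
manifolds. The answer is affirmative (Theorem \ref{main}), even when some
leaves are points. Allowing these singular leaves is what enables us to pass
to products with an arbitrary second factor (Theorem \ref{product}), and so
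to all simply connected symmetric spaces of non-negative curvature.

In constant curvature the structure equations determine the full covariant
derivative of the integrability tensor, whereas the Einstein condition only
gives traces. We compensate for this with a divergence identity whose right
hand side is a sum of squares, a method familiar from uniqueness theorems in
Relativity such as \cite{Ro}. The argument is global, and we do not address
the purely local form of the question.

Section 2 collects the structure equations and the local models that we
quote. The two theorems are stated in Section 3. We then prove the first
one, show by examples that its hypotheses are needed, and prove the second.
The last section contains the applications.

\section{Preliminaries}

\subsection{Riemannian flows}

Manifolds are smooth and connected, and \emph{closed} means compact without
boundary. A singular Riemannian foliation of $(M,g)$ is a partition $\F$ into
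connected immersed submanifolds, the leaves, with two properties: their
tangent spaces are spanned by smooth vector fields tangent to all the leaves,
and a geodesic orthogonal to one leaf is orthogonal to every leaf that it
meets (see \cite[Chapter 6]{Mo}). We call $\F$ a \emph{singular Riemannian
flow} if the largest dimension of a leaf is one. The union $M_0$ of the
one-dimensional leaves is then open and dense, and we put $Z=M\setminus M_0$.
If $Z=\emptyset$ we say that $\F$ is a \emph{Riemannian flow}. No
orientability is assumed. We call $\F$ \emph{homogeneous} if its leaves are
the integral curves of a Killing vector field.

We write $g=\langle\cdot,\cdot\rangle$, identify vectors with $1$-forms, and
put $a\odot b=a\otimes b+b\otimes a$. On $M_0$, let $u$ be a local unit field
tangent to $\F$. Vectors orthogonal to $u$ are called horizontal. We define
\[
\kappa=\nabla_uu,\qquad AX=\nabla_Xu\quad(X\text{ horizontal}).
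\]
The foliation is Riemannian on $M_0$ exactly when $A$ is skew-symmetric, that
is, when $\mathcal{L}_ug=u\odot\kappa$. In particular $\dv u=0$.

A function is \emph{basic} if it is constant along the leaves, and a
horizontal field $X$ is \emph{basic} if $[u,X]$ is a multiple of $u$, in which
case $[u,X]=-\langle\kappa,X\rangle u$. For a horizontal tensor $B$ we denote
by $\dot B$ the tensor obtained by applying $u$ to the components of $B$ in a
basic frame. For horizontal $X,Y$ let $D_XY$ be the horizontal part of
$\nabla_XY$, and let $DY$ be the endomorphism $X\mapsto D_XY$. On basic
fields, $D$ is the Levi-Civita connection of the local quotient. We have
\begin{gather}
\nabla_XY=D_XY-\langle AX,Y\rangle u,\qquad
\nabla_uY=\dot Y+AY-\langle\kappa,Y\rangle u,\label{nabla}\\
\dv Y=\tr DY-\langle\kappa,Y\rangle .\label{div}
\end{gather}
Since the coefficients of $D$ in a basic frame are basic, we also have
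\begin{equation}
(D_XB)^{\textstyle\cdot}=D_X\dot B-\langle\kappa,X\rangle\dot B
\qquad(X\text{ basic}).\label{comm}
\end{equation}
Finally, the Ricci identity gives, for arbitrary vector fields $V$ and $W$,
the Bochner--Yano formula
\begin{equation}
\dv(\nabla_WV)-W(\dv V)=\tr(\nabla V\circ\nabla W)+\Ric(V,W).\label{yano}
\end{equation}

Items (a) and (b) below are classical. Item (c) is the derivative along the
leaves of the mixed Einstein equation. Norms of tensors are Hilbert--Schmidt
norms.

\begin{proposition}\label{structure}
If $\Ric=\lambda g$ with $\lambda$ constant, then on $M_0$:
\begin{description}
\item[(a)] $\dv\kappa=\lambda-|A|^2$, and this function is basic;
\item[(b)] the skew-symmetric part of $D\kappa$ is $\dot A$;
\item[(c)] every horizontal field $Y$ satisfies
\[
\dv(\dot AY)=\tr(\dot A\circ DY)+2\langle\dot AY,\kappa\rangle
+2\langle AY,\dot\kappa\rangle .
\]
\end{description}
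\end{proposition}

\begin{proof}
The formula in (a) is (\ref{yano}) with $V=W=u$. By O'Neill's formula
\cite{ON}, the sectional curvature of the local quotient on an orthonormal
pair $X,Y$ exceeds that of $M$ by $3\langle AX,Y\rangle^2$. The scalar
curvature of the quotient is therefore $(n-2)\lambda+3|A|^2$, where
$n=\dim M$. Hence $|A|^2$ is basic.

For a basic field $X$, the horizontal part of
$R(u,X)u=\nabla_u(AX)-\nabla_X\kappa-\nabla_{[u,X]}u$ is
\[
\dot AX+A^2X-D_X\kappa+\langle\kappa,X\rangle\kappa .
\]
This is a symmetric endomorphism applied to $X$, which gives (b).

Let $(e_i)$ be an orthonormal basic frame. For a horizontal endomorphism $B$
put $(\delta B)(Y)=\sum_i\langle(D_{e_i}B)Y,e_i\rangle$. From (\ref{div}),
\begin{equation}
\dv(BY)=(\delta B)(Y)+\tr(B\circ DY)-\langle BY,\kappa\rangle.\label{divB}
\end{equation}
Formula (\ref{yano}) with $V=u$, $W=Y$ reads
$\dv(AY)=\tr(A\circ DY)+\langle AY,\kappa\rangle$, so that
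$(\delta A)(Y)=2\langle AY,\kappa\rangle$. We take $Y$ basic and apply $u$.
By (\ref{comm}) we get
\[
(\delta\dot A)(Y)=3\langle\dot AY,\kappa\rangle+2\langle AY,\dot\kappa\rangle .
\]
This identity is tensorial in $Y$, and (c) follows from (\ref{divB}) with
$B=\dot A$.
\end{proof}

\subsection{Local models}

We shall use the following known results.

\begin{theorem}\label{models}
Let $\F$ be a singular Riemannian flow on a closed manifold $M$.
\begin{description}
\item[(a)] \emph{(\cite[Chapter 6]{Mo}, see also \cite{LT}.)} For $q\in Z$
there is a singular Riemannian foliation $\F_q$ of the Euclidean space $T_qM$,
invariant under positive homotheties, which $\exp_q$ identifies with $\F$ on
a small ball. Its leaves lie in the spheres centred at the origin, and it
restricts to a singular Riemannian foliation of the unit sphere.
\item[(b)] \emph{(\cite{Al}.)} The foliated manifold $M_0$ is diffeomorphic
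to a saturated open subset of a closed Riemannian manifold $\hat M$ endowed
with a Riemannian flow.
\item[(c)] \emph{(\cite{Ca}.)} Suppose that $Z=\emptyset$ and that $M$ and
$\F$ are oriented. Then the closure of any leaf has arbitrarily small
saturated neighbourhoods on which $\F$ is diffeomorphic to the suspension of
an isometry of $T^k\times B^m$, the product of a flat torus and a Euclidean
ball, with $k,m\geq0$.
\end{description}
\end{theorem}

By a \emph{toral chart} $(U,T,\xi)$ we mean a saturated open set $U\subset M$,
a smooth action of a torus $T$ on $U$, and the generator $\xi$ of a dense
one-parameter subgroup of $T$ whose orbits are the leaves in $U$. The action
is not assumed to preserve $g$. The $T$-orbits are the closures of the leaves,
so the intersection of two toral charts is invariant under both tori, and
basic functions are $T$-invariant. The neighbourhoods in (c) are toral charts,
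because the suspension flow lies in the compact isometry group of the flat
metric of the suspension.

\section{Classification theorem}

\begin{theorem}\label{main}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq2$ with
$\Ric=\lambda g$, $\lambda\in\mathbb{R}$, and let $\F$ be a singular
Riemannian flow on $M$. Then one of the following holds.
\begin{enumerate}
\item $\lambda=0$, there are no singular leaves, and $\F$ is tangent to a
parallel line field.
\item $\lambda>0$, and the lift of $\F$ to the universal covering is
homogeneous.
\end{enumerate}
In both cases $\F$ is homogeneous on $M$ or on a double covering of $M$.
\end{theorem}

On a pseudo-Riemannian manifold, we call \emph{rigid flow} a vector field $u$
with $\langle u,u\rangle=\pm1$ such that $\mathcal{L}_ug$ vanishes on
$u^\perp\times u^\perp$. This covers both oriented Riemannian flows and the
rigid motions of Born.

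\begin{theorem}\label{product}
Let $N$ be a closed simply connected Einstein Riemannian manifold of dimension
at least two, let $P$ be any pseudo-Riemannian manifold, and let $u$ be a
rigid flow on $N\times P$. Then either
\begin{enumerate}
\item $u$ is the lift of a rigid flow on $P$, or
\item there is a positive function $\sigma$ such that $\sigma u$ is a Killing
field.
\end{enumerate}
\end{theorem}

\begin{remark}\label{unique}
Let $K\not\equiv0$ and $J$ be Killing fields of a Riemannian manifold, with
$J=cK$ where $K\neq0$. Then $dc\odot K=0$, so $c$ is locally constant. As a
Killing field vanishing on an open set is zero, $J$ is a constant multiple of
$K$. Thus the Killing field in Theorem \ref{main}-2 is unique up to scale,
and the finite group $\pi_1(M)$ acts on it by signs. This accounts for the
last assertion of the theorem.
\end{remark}

\section{Proof of Theorem \ref{main}}

We argue by induction on $n$. The inductive hypothesis is applied only to the
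round sphere $S^{n-1}$, in \S\ref{singular}.

\subsection{A divergence identity}

Let $\ell$ be a positive basic function. We regard $\ell u$ as a candidate for
the Killing field and put
\[
p=-\nabla\log\ell,\qquad\beta=\kappa-p,
\]
so that
\begin{equation}
\mathcal{L}_{\ell u}\,g=\ell\,u\odot\beta .\label{killing}
\end{equation}
Let $\Sigma$ be the symmetric part of $D\beta$, and let
\[
E=\Sigma-p\odot\beta-\beta\otimes\beta .
\]
None of $\kappa$, $\beta$, $E$ depends on the sign of $u$.

\begin{proposition}\label{identity}
If $\Ric=\lambda g$ and $\dv(\ell\beta)=0$, then
\begin{align}
\dv(\ell^2E\beta)&=\ell^2\left(|E|^2+2|A\beta|^2+|A|^2|\beta|^2\right),
\label{I1}\\
\beta\left(\ell^4|\beta|^2\right)&=2\ell^4\left(\langle E\beta,\beta\rangle
+|\beta|^4\right).\label{I2}
\end{align}
\end{proposition}

\begin{proof}
Put $b=|\beta|^2$ and $\phi=\langle p,\beta\rangle$. The hypothesis says that
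$\dv\beta=\phi$. The field $p$ is basic and $Dp$ is symmetric. Hence
$\dot\beta=\dot\kappa$ and, by Proposition \ref{structure}-(b),
$D\beta=\Sigma+\dot A$. From (\ref{nabla}) we get
$\nabla_\beta\beta=\Sigma\beta+\dot A\beta$ and
\[
\tr(\nabla\beta\circ\nabla\beta)=|\Sigma|^2-|\dot A|^2
+2\langle A\beta,\dot\kappa\rangle+2|A\beta|^2+(\phi+b)^2 .
\]
Since $\beta(\phi)=\dv(\phi\beta)-\phi^2$, formula (\ref{yano}) with
$V=W=\beta$ becomes
\begin{equation}
\begin{split}
\dv(\Sigma\beta+\dot A\beta-\phi\beta)={}&|\Sigma|^2-|\dot A|^2
+2\langle A\beta,\dot\kappa\rangle\\
&+2|A\beta|^2+2\phi b+b^2+\lambda b .
\end{split}\label{a1}
\end{equation}
Proposition \ref{structure}-(c) with $Y=\beta$ gives
\begin{equation}
\dv(\dot A\beta)=-|\dot A|^2+2\langle\dot A\beta,\kappa\rangle
+2\langle A\beta,\dot\kappa\rangle .\label{a2}
\end{equation}
Proposition \ref{structure}-(a), together with
$\kappa(b)=2\langle D_\kappa\beta,\beta\rangle$, gives
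\begin{equation}
\dv(b\kappa)=2\langle\Sigma\beta,\kappa\rangle
-2\langle\dot A\beta,\kappa\rangle+\lambda b-|A|^2b .\label{a3}
\end{equation}
Now $E\beta=\Sigma\beta-\phi\beta-b\kappa$. When we subtract (\ref{a2}) and
(\ref{a3}) from (\ref{a1}), all the terms containing $\dot A$, $\dot\kappa$
or $\lambda$ cancel, and we are left with
\[
\dv(E\beta)=|\Sigma|^2-2\langle\Sigma\beta,p+\beta\rangle+2\phi b+b^2
+2|A\beta|^2+|A|^2b .
\]
On the other hand,
\begin{align*}
-2\langle E\beta,p\rangle&=-2\langle\Sigma\beta,p\rangle+2\phi^2+2b|p|^2
+2\phi b,\\
|E|^2&=|\Sigma|^2-4\langle\Sigma\beta,p\rangle-2\langle\Sigma\beta,\beta\rangle
+2\phi^2+2b|p|^2+4\phi b+b^2 .
\end{align*}
As $\ell^{-2}\dv(\ell^2E\beta)=\dv(E\beta)-2\langle E\beta,p\rangle$, this
proves (\ref{I1}). Formula (\ref{I2}) follows from
$\beta(\ell^4)=-4\phi\ell^4$ and
$\beta(b)=2\langle\Sigma\beta,\beta\rangle
=2\langle E\beta,\beta\rangle+4\phi b+2b^2$.
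\end{proof}

\medskip

In a toral chart $(U,T,\xi)$ our choice of $\ell$ will be the mean length
\begin{equation}
\ell_U(x)=\int_T|\xi|(t\cdot x)\,dt ,\label{mean}
\end{equation}
where $dt$ is the Haar probability measure. This function is smooth, positive
and basic on $U_0=U\cap M_0$.

\subsection{The singular leaves}\label{singular}

\begin{proposition}\label{asymptotics}
Suppose that $Z\neq\emptyset$, and let $r$ be the distance to $Z$. Then $Z$ is
a closed submanifold whose components have codimension at least two. Every
$q\in Z$ lies in a toral chart $U$ such that, near $q$ and for $\ell=\ell_U$,
\begin{equation}
\ell=O(r),\qquad|\beta|=O(1),\qquad|E|=O(r^{-2}).\label{bounds}
\end{equation}
Moreover, $\langle\kappa,r\nabla r\rangle\to-1$ uniformly as $r\to0$.
\end{proposition}

\begin{proof}
Since $M_0$ is dense, the foliation $\F_q$ of Theorem \ref{models}-(a)
restricts to a singular Riemannian flow on $S^{n-1}$. If $n=2$, this flow has
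a single leaf: a point leaf would force all the nearby leaves to be points.
If $n\geq3$, it is homogeneous by the inductive hypothesis. In both cases, in
normal coordinates $x$ on a small ball $U$ centred at $q$, the leaves are the
orbits of $\xi=Lx$ for a skew-symmetric matrix $L\neq0$. This is a toral
chart, $T$ being the closure of $\{e^{sL}\}$. The set $Z\cap U$ is given by
$\ker L$, and $\operatorname{rank}L\geq2$.

For $z\in\ker L$ near $0$ and small $\rho$, consider the metric $g_{z,\rho}$
with coefficients $g_{ij}(z+\rho x)$. For $\rho>0$ it is $\rho^{-2}$ times the
pull-back of $g$ by the map $x\mapsto z+\rho x$, which commutes with $T$. The
family is smooth up to $\rho=0$, where it is the constant metric $g(z)$. By
continuity, the orbits of $Lx$ form a Riemannian flow for $g(z)$ outside
$\ker L$. This means that $g(z)(Lv,v)=0$ whenever $v$ is $g(z)$-orthogonal to
some non-zero vector of $\operatorname{im}L$. Every $v$ has this property, as
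$\operatorname{rank}L\geq2$. Hence $Lx$ is a Killing field of $g(z)$.

Let $\ell_{z,\rho}$, $\beta_{z,\rho}$, $E_{z,\rho}$ be the objects defined by
$g_{z,\rho}$, evaluated at a point $y$ of the unit sphere of
$\operatorname{im}L$. They are smooth in $(z,\rho,y)$, including $\rho=0$. At
the point $z+\rho y$, where $r$ is comparable to $\rho$, we have
\[
\ell=\rho\,\ell_{z,\rho},\qquad|\beta|=\rho^{-1}|\beta_{z,\rho}|,\qquad
|E|=\rho^{-2}|E_{z,\rho}| .
\]
For $\rho=0$ the length of $\xi$ is $T$-invariant, so $\ell u=\pm\xi$ is a
Killing field and $\beta_{z,0}=0$ by (\ref{killing}). This proves
(\ref{bounds}).

Finally, $r^2$ is smooth near $Z$, and $\rho^{-2}r^2(z+\rho x)$ converges
smoothly to the squared $g(z)$-distance from $x$ to $\ker L$. For $g(z)$ we
have $\operatorname{im}L\perp\ker L$ and $\kappa=L^2y/|Ly|^2$ at $y$. Thus
$\langle\kappa,r\nabla r\rangle$ tends to $\langle L^2y,y\rangle/|Ly|^2=-1$.
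The convergence is uniform because $Z$ is compact.
\end{proof}

\begin{proposition}\label{vanishing}
Let $\ell$ be a positive basic function on $M_0$ with $\dv(\ell\beta)=0$. If
$Z\neq\emptyset$, assume also that \emph{(\ref{bounds})} holds. Then
$\beta=0$.
\end{proposition}

\begin{proof}
The field $\ell^2E\beta$ is bounded. Since $Z$ has codimension at least two,
there are functions $0\leq\chi_\varepsilon\leq1$, vanishing for
$r\leq\varepsilon$ and equal to $1$ for $r\geq2\varepsilon$, with
$\int|\nabla\chi_\varepsilon|\,\vol\to0$ as $\varepsilon\to0$. If
$Z=\emptyset$ we take $\chi_\varepsilon=1$. We multiply (\ref{I1}) by
$\chi_\varepsilon$, integrate by parts and let $\varepsilon\to0$. This gives
$E=0$.

The function $\ell^4|\beta|^2$ tends to zero at $Z$. If it were not
identically zero, it would attain a positive maximum in $M_0$. At that point
the left hand side of (\ref{I2}) would vanish, while the right hand side would
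be $2\ell^4|\beta|^4>0$.
\end{proof}

\subsection{Case $\lambda\leq0$}

For regular flows the argument is essentially that of \cite{Ra}. Suppose first
that $Z\neq\emptyset$. Choose $\varepsilon$ so small that $r$ is smooth and
$\langle\kappa,\nabla r\rangle<0$ for $0<r\leq2\varepsilon$. Let $\chi$ be a
smooth non-decreasing function of $r$, with $\chi=0$ for $r\leq\varepsilon$
and $\chi=1$ for $r\geq2\varepsilon$. Proposition \ref{structure}-(a) gives
\[
\int_M\chi\,(\lambda-|A|^2)\,\vol
=-\int_M\chi'(r)\langle\kappa,\nabla r\rangle\,\vol>0,
\]
which is impossible. Thus $Z=\emptyset$ and $\int_M(\lambda-|A|^2)\,\vol=0$.
It follows that $\lambda=0$, $A=0$ and $\dv\kappa=0$. Proposition
\ref{vanishing} with $\ell=1$ now gives $\kappa=0$, and hence $\nabla u=0$.

\subsection{Case $\lambda>0$}

By Myers' theorem we may assume that $M$ is simply connected. Near a point of
$Z$ the foliation of $M_0$ is oriented by the field $Lx$, and $Z$ does not
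disconnect any connected open set. The orientation covering of $\F|_{M_0}$
therefore extends to a double covering of $M$, which must be trivial. We thus
have a unit tangent field $u$ on all of $M_0$.

We claim that $M$ is covered by toral charts. For the points of $Z$ this is
Proposition \ref{asymptotics}. A leaf in $M_0$ cannot accumulate at a point
$q\in Z$, since the leaves near $q$ lie in spheres centred at $q$. Its closure
is thus a compact subset of $M_0$. As $M_0$ and $\F|_{M_0}$ are oriented,
$M_0$ lifts to the finite covering of $\hat M$ that orients both $\hat M$ and
its flow. Theorem \ref{models}-(c), applied to that covering, proves the
claim.

The next result says that $-\nabla\log\ell_U$ is the basic component of
$\kappa$ in the sense of \cite{AL}, and that the Einstein condition then
provides the hypothesis of Proposition \ref{identity}.

\begin{proposition}\label{weight}
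Let $(U,T,\xi)$ be a toral chart and let $\ell=\ell_U$. Then
\begin{equation}
\int_{U_0}\langle\beta,Y\rangle\,\vol=0\label{orth}
\end{equation}
for every basic field $Y$ with compact support in $U_0$. Moreover,
$\dv(\ell\beta)=0$ on $U_0$. If $U'$ is another toral chart, then
$\ell_U/\ell_{U'}$ is locally constant on $U_0\cap U'_0$.
\end{proposition}

\begin{proof}
We may assume that $\xi=\nu u$ with $\nu=|\xi|$. Since $\dv u=0$, the measure
$\mu=\nu^{-1}\vol$ is preserved by $\xi$, and hence by $T$.

Let $W$ be a basic field with compact support in $U_0$. Then $[\xi,W]=c\,\xi$
with $c=-\langle\kappa,W\rangle-W(\log\nu)$, and by (\ref{div}) the divergence
of $W$ with respect to $\mu$ is $\tr DW+c$. By averaging we obtain a
$T$-invariant $1$-form $\theta$ on $U_0$ with $\theta(\xi)=1$. Then
$c=\theta([\xi,W])=\xi(\theta(W))$, so that $\int c\,\mu=0$. Therefore
\begin{equation}
\int\tr DW\,\mu=0 .\label{stokes}
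\end{equation}
For a basic function $F$ with compact support we have
$\int F\,\vol=\int F\nu\,\mu=\int F\ell\,\mu$. The functions $\tr DY$ and
$Y(\log\ell)$ are basic. Using (\ref{div}) and then (\ref{stokes}) with
$W=\ell Y$, we get
\[
\int\langle\beta,Y\rangle\,\vol=\int\left(\tr DY+Y(\log\ell)\right)\vol
=\int\tr D(\ell Y)\,\mu=0 .
\]
This is (\ref{orth}).

By (\ref{div}), the function
\[
F=\dv(\ell\beta)=\dv(\nabla\ell+\ell\kappa)=\tr D\nabla\ell+\ell\dv\kappa
\]
is basic, in view of Proposition \ref{structure}-(a). Let $\chi\geq0$ be a
basic function with compact support in $U_0$. Averaging over $T$ produces such
a function which is positive at any given point. By (\ref{orth}),
\[
\int\chi F^2\,\vol=-\int\langle\beta,\ell\,\nabla(\chi F)\rangle\,\vol=0,
\]
and so $F=0$.

For the last assertion, let $X=\nabla\log(\ell_U/\ell_{U'})$ and take $\chi$
supported in $U_0\cap U_0'$. We apply (\ref{orth}) to $Y=\chi X$ in both
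charts and subtract. This gives $\int\chi|X|^2\,\vol=0$, hence $X=0$.
\end{proof}

\medskip

We can now finish the proof. Since $Z$ does not disconnect connected open
sets, the functions $\log(\ell_U/\ell_{U'})$ extend to locally constant
functions on $U\cap U'$. They form a \v{C}ech cocycle, which is a coboundary
because $H^1(M,\mathbb{R})=0$. After multiplying the $\ell_U$ by locally
constant positive factors, we obtain a single positive basic function $\ell$
on $M_0$. It satisfies $\dv(\ell\beta)=0$ and (\ref{bounds}). By Proposition
\ref{vanishing} we have $\beta=0$, so $K=\ell u$ is a Killing field on $M_0$
by (\ref{killing}).

We extend $K$ continuously by zero on $Z$. The cut-off functions
$\chi_\varepsilon$ show that $\mathcal{L}_Kg=0$ holds on $M$ in the sense of
distributions. The Killing operator has injective symbol, so $K$ is smooth.
It spans the tangent lines of the leaves on $M_0$ and vanishes on $Z$. Its
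orbits are therefore the leaves of $\F$, and Theorem \ref{main} is proved.

\section{Examples: the Hopf fibration and the hyperbolic plane}

The Einstein condition cannot be relaxed to a pinching condition. Write the
round metric of $S^{2m+1}$, $m\geq1$, as $h+\eta\otimes\eta$, where $\eta$ is
dual to the unit Hopf field $\xi$. For any function $\psi$, the Hopf fibration
is a Riemannian flow of $h+e^{2\psi}\eta\otimes\eta$, and
$\kappa=-d\psi+\xi(\psi)\eta$. On horizontal vectors we have
$d\kappa=\xi(\psi)\,d\eta$. A homogeneous flow has $\kappa=-d\log|K|$, so this
flow is not homogeneous unless $\xi(\psi)=0$. Such metrics can be taken
arbitrarily close to the round one.

Compactness cannot be relaxed to completeness either. For a smooth function
$k\colon\mathbb{R}\to[-\frac12,\frac12]$, the metric
\[
dx^2+\left(\cosh x+k(t)\sinh x\right)^2dt^2
\]
on $\mathbb{R}^2$ is complete and has curvature $-1$. The curves
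$x=\mathrm{const}$ form a Riemannian flow, and $|\kappa|=|k(t)|$ along $x=0$.
The flow is thus not homogeneous if $k$ is not constant. This is the
well-known flat case of \cite{GG}.

\section{Proof of Theorem \ref{product}}

We have $\mathcal{L}_ug=u\odot\alpha$ for a smooth $1$-form $\alpha$. An
equation of the same form holds for $\sigma u$, $\sigma>0$, with $\alpha$
replaced by $\alpha+d\log\sigma$. For a vector field $\xi$ on $N\times P$ and
$y\in P$, let $\xi^y$ be the field on $N$ given by the $N$-component of $\xi$
along $N\times\{y\}$, and similarly for $1$-forms. If
$\mathcal{L}_\xi g=\xi\odot\alpha$, then
\begin{gather}
\mathcal{L}_{\xi^y}g_N=\xi^y\odot\alpha^y,\label{NN}\\
\langle\partial_Y\xi^y,X\rangle+X\langle\xi,Y\rangle
=\langle\xi^y,X\rangle\alpha(Y)+\alpha(X)\langle\xi,Y\rangle\label{NP}
\end{gather}
for $X\in TN$ and $Y\in T_yP$. Let $\Omega\subset P$ be the open set of those
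$y$ for which $u^y\not\equiv0$.

\subsection{Case $\Omega=\emptyset$}

Equation (\ref{NP}) gives $\partial_Xu=\alpha(X)u$. Since
$\langle u,u\rangle=\pm1$, we get $\partial_Xu=0$. Thus $u$ is the lift of a
vector field on $P$, which is clearly a rigid flow.

\subsection{Case $\Omega\neq\emptyset$}

Let $\Omega_0$ be a component of $\Omega$ and let $y\in\Omega_0$. Along a
geodesic $\gamma$ of $N$, equation (\ref{NN}) gives
\[
\tfrac{d}{dt}\langle u^y,\gamma'\rangle
=\langle u^y,\gamma'\rangle\,\alpha^y(\gamma').
\]
The orbits of $u^y$ therefore form a singular Riemannian flow on $N$. By
Theorem \ref{main}, $u^y$ is a multiple $aK$ of a Killing field on the dense
set where it does not vanish. There (\ref{NN}) gives $\alpha^y=da/a$. Hence
$\alpha^y$ is closed, and so exact, on $N$. Its primitive vanishing at a fixed
point of $N$ depends smoothly on $y$. We thus obtain a field $\xi=\sigma u$ on
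$N\times\Omega_0$, $\sigma>0$, whose form $\alpha$ vanishes on $TN$. In
particular all the $\xi^y$ are Killing fields.

Fix $y\in\Omega_0$ and $Y\in T_yP$. Then $J=\partial_Y\xi^y$ is a Killing field
on $N$, and $\psi=\langle\xi,Y\rangle$ is a function on $N$. Equation
(\ref{NP}) reads
\begin{equation}
J+\nabla\psi=\alpha(Y)\,\xi^y .\label{J}
\end{equation}
A geodesic $\gamma$ which starts orthogonally to $\xi^y$ remains orthogonal to
it. Along $\gamma$, the derivative of the bounded function $\psi$ is then the
constant $-\langle J,\gamma'\rangle$, which must vanish. It follows that $J$
and $\nabla\psi$ are pointwise multiples of $\xi^y$. By Remark \ref{unique},
$J$ is a constant multiple of $\xi^y$. The line $\mathbb{R}\xi^y$ in the space
of Killing fields of $N$ is therefore independent of $y\in\Omega_0$. After
multiplying $\sigma$ by a positive function of $y$, we may assume that
$\xi^y=K$ is a fixed Killing field, so that $J=0$.

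Suppose that $\psi$ is not constant, and let $S$ be a component of a non-empty
regular level set. Along $S$ the field $K$ is normal and nowhere zero. Since
$N$ is closed and simply connected, $S$ bounds a compact domain, and this
contradicts $\dv K=0$. Hence $\psi$ is constant, and (\ref{J}) gives
$\alpha(Y)=0$. We conclude that $\xi$ is a Killing field on $N\times\Omega_0$.

It remains to see that $\Omega_0=P$. Otherwise there is a smooth path
$c\colon[0,1]\to P$ with $c([0,1))\subset\Omega_0$ and $c(1)\notin\Omega$.
Choose $x\in N$ with $K(x)\neq0$. Along $(x,c(t))$ the pair $(\xi,\nabla\xi)$
satisfies the equations of Killing transport, a linear system whose
coefficients are continuous on $[0,1]$. So $\xi=\sigma u$ stays bounded, and
therefore so does $\sigma$. But then $K(x)=\sigma\,u^{c(t)}(x)\to0$ as
$t\to1$, which is a contradiction. This proves Theorem \ref{product}.

\section{Symmetric spaces and other applications}

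\begin{proposition}
Let $M=\mathbb{R}^k\times N$, $k\geq0$, where $N$ is a closed simply connected
Riemannian manifold with parallel Ricci tensor. Then every Riemannian flow on
$M$ is homogeneous. In particular, this holds for every simply connected
symmetric space of non-negative curvature.
\end{proposition}

\begin{proof}
The flow is orientable because $M$ is simply connected. By the de Rham
theorem, $N$ is a product of closed simply connected Einstein manifolds. We
apply Theorem \ref{product} to these factors one at a time. Either we obtain a
Killing field at some step, or the flow is lifted from $\mathbb{R}^k$. In the
latter case it is homogeneous by \cite{GG}. A simply connected symmetric space
of non-negative curvature is the product of a Euclidean space and a symmetric
space of compact type, which gives the last assertion.
\end{proof}

\begin{proposition}
Let $M$ be a closed simply connected Einstein Riemannian manifold. Every
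Riemannian submersion $M\to B$ with connected one-dimensional fibres is the
quotient by a free isometric action of the circle.
\end{proposition}

\begin{proof}
By Theorem \ref{main} the fibres are the orbits of a Killing field $K$. The
closure of its flow is a torus $T$ of isometries, and $T$ has the same orbits
because the fibres are closed. An effective torus action has a free orbit, so
$T$ is a circle. An element of $T$ fixing a point $x$ fixes $K(x)$. It also
fixes the horizontal vectors at $x$, since it induces the identity on $B$. It
is therefore the identity.
\end{proof}

\medskip

Our last statement is a Herglotz--Noether theorem for generalized Einstein
static universes. It needs no hypothesis on the rotation.

\begin{proposition}
Let $(N,g)$ be a closed simply connected Einstein Riemannian manifold. Every
Born rigid motion defined on the whole of $(N\times\mathbb{R},\,g-dt^2)$ is
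tangent to a timelike Killing field.
\end{proposition}

\begin{proof}
We apply Theorem \ref{product} with $P=(\mathbb{R},-dt^2)$. In the first
alternative $u=\pm\partial_t$, which is itself a Killing field.
\end{proof}

\end{document}
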